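\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[title]{appendix}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\ka{\kappa}
\newcommand\FF{\mathcal F}
\newcommand\EE{\mathcal E}
\newcommand\KK{\mathcal K}
\newcommand\Sop{\mathcal S}
\newcommand\supp{\operatorname{supp}}
\newcommand\dive{\operatorname{div}}

\begin{document}
\title{Global compactness for Moser--Trudinger type equations\\ on compact Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We classify the Palais--Smale sequences of the energy associated to
$$\Delta_g u+\la\Big(ue^{u^2}-\frac1{|S|}\int_S ue^{u^2}dv_g\Big)=0\quad\text{in }S,\qquad \int_S u\,dv_g=0,$$
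on a compact Riemann surface $(S,g)$, and those of the Dirichlet problem in a planar domain. No assumption is made on sign, symmetry or energy level. Up to an error tending to zero in $H^1$, every such sequence is the sum of a solution and of finitely many profiles. The profiles solve a two-sided obstacle problem on finite metric trees. Conversely, every sum of this kind occurs. The energies of the profiles fill the half-line $[2\pi,+\infty)$, but only Moser functions are stationary under quasiconformal changes of variables. We deduce that the deformation lemma holds at every level which is not a critical value plus a multiple of $2\pi$. In particular, every min-max value is quantized.
\end{abstract}

\section{Introduction}
\noindent Let $(S,g)$ be a compact connected Riemann surface with a conformal metric. We write $|S|$, $\Delta_g$, $dv_g$ and $d$ for its area, Laplacian, area element and distance. We study the loss of compactness in the problem
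\begin{equation}\label{mt}
\Delta_g u+\la\Big(hf(u)-\frac1{|S|}\int_S hf(u)\,dv_g\Big)=0\quad\text{in }S,\qquad \int_S u\,dv_g=0,
\end{equation}
where $\la>0$. The main example is $h\equiv1$, $f(u)=ue^{u^2}$, the Euler--Lagrange equation of the Moser--Trudinger inequality on $S$ \cite{Mo,Fo}. We allow any positive Lipschitz function $h$, and any continuous nondecreasing $f$ with $f(0)=0$ such that
\begin{equation}\label{hyp}
\lim_{|s|\to\infty}\frac{f(s)}{sF(s)}=2,\qquad\text{where }F(s)=\int_0^sf .
\end{equation}
Integrating \eqref{hyp} gives $\log F(s)\sim s^2$ and $\log|f(s)|\sim s^2$ as $|s|\to\infty$.

Let $\bar H=\{u\in H^1(S):\int_Su\,dv_g=0\}$, with scalar product $\langle u,v\rangle=\int_S\nabla u\cdot\nabla v\,dv_g$ and norm $\|\cdot\|$. The solutions of \eqref{mt} are the critical points of the $C^1$ functional
\begin{equation}\label{energy}
J_\la(u)=\frac12\|u\|^2-\la\FF(u),\qquad \FF(u)=\int_ShF(u)\,dv_g,\qquad u\in\bar H .
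\end{equation}
This functional does not satisfy the Palais--Smale condition. For the critical Sobolev exponent in dimension three or more, the corresponding failure is described by Struwe's global compactness theorem \cite{St}. There a Palais--Smale sequence is a solution plus finitely many bubbles, up to an error which vanishes in energy, and this is what makes min-max methods usable at high levels.

\medskip
The search for a two-dimensional counterpart began in the flat case. In a smooth bounded domain $\Omega\subset\R^2$ the problem and its energy are
\begin{equation}\label{flat}
\Delta u+\la f(u)=0\ \text{ in }\Omega,\quad u=0\ \text{ on }\partial\Omega,\qquad I_\la(u)=\frac12\int_\Omega|\nabla u|^2-\la\int_\Omega F(u).
\end{equation}
For exact positive solutions, after the work of Adimurthi and Struwe \cite{AS}, Druet \cite{Dru} proved the following.

\medskip
{\it Let $f(u)=ue^{u^2}$, and let $u_n$ be positive solutions of \eqref{flat} with parameters $\la_n\to\la\ge0$ and bounded energy. Then, along a subsequence, $I_{\la_n}(u_n)\to I_\la(u_0)+2\pi k$, where $u_0$ is the weak limit and $k\ge0$ is an integer.}

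\medskip
\noindent See \cite{Ya} for closed surfaces, \cite{DT} for a finer description, and \cite{MTV} for new phenomena when the sign changes. Solutions with $k$ bubbles and energy close to $2\pi k$ were constructed by del Pino, Musso and Ruf \cite{dMR} for \eqref{flat}, and by Figueroa and Musso \cite{FM} for \eqref{mt}.

Palais--Smale sequences behave much worse. Adimurthi and Prashanth \cite{AP} found non-compact ones at the levels $2\pi k$. Costa and Tintarev \cite{CT} found them at every level above $2\pi$, using a large family of radial profiles which they called toy pyramids. They also used such profiles to describe critical sequences, by means of a profile decomposition for the Trudinger embedding. Decompositions of that kind \cite{AT,BMM} control the remainder in the Orlicz norm, which does not control its energy. In \cite{FM} a complete classification of Palais--Smale sequences is regarded as out of reach. In \cite{MMT} the examples of \cite{CT} are singled out as the obstacle to direct variational methods, and the existence theorems of \cite{DMMT,MMT} avoid them by working with exact solutions of approximating problems. For the Liouville functional, in contrast, quantization of Palais--Smale sequences was recently obtained in \cite{MMM}.

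\medskip
We answer two questions. What are all the Palais--Smale sequences? At which levels can they obstruct a min-max argument?

\medskip
We let the parameter vary, so as to include the regime $\la\to0$ of \cite{FM}. Fix positive numbers $\la_n\to\la\in[0,+\infty)$, and put
$$\ka_n=0\quad\text{if }\la>0,\qquad\qquad \ka_n=\log(1/\la_n)\quad\text{if }\la=0 .$$
A \emph{Palais--Smale sequence at level $c$} is a sequence $u_n\in\bar H$ with
\begin{equation}\label{PS}
J_{\la_n}(u_n)\to c\in\R,\qquad \|J_{\la_n}'(u_n)\|\to0 .
\end{equation}
This also covers the Palais--Smale sequences of $\FF$ on a sphere $\|u\|^2=\beta$ at a positive level, with $\la_n=\beta/\int_Shu_nf(u_n)\,dv_g$. When $\la=0$, the only solution of \eqref{mt} is $u_0=0$.

Let $L(x,y)=\log_+\big(1/d(x,y)^2\big)$. For $s\ge0$, let $B(\xi,s)$ be the geodesic ball with centre $\xi$ and radius $e^{-s/2}$, and let $A_su(\xi)$ be the mean of $u$ over it. The \emph{Moser function} $M_{\xi,s}\in\bar H$ is defined by
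\begin{equation}\label{moser}
\langle M_{\xi,s},u\rangle=4\pi A_su(\xi)\qquad\text{for all }u\in\bar H .
\end{equation}
It equals $\min\{s,L(\cdot,\xi)\}$ up to a bounded error.

A \emph{tree} $T$ is a finite metric tree with a root $o$, from which several edges may start. Its leaves are its endpoints other than $o$. For $a,b\in T$ we write $|a|$ for the distance from $o$ to $a$, and $a\wedge b$ for the length of $[o,a]\cap[o,b]$. The potential of a finite signed measure $\nu$ on $T$ is
$$\psi(a)=\int_T(a\wedge b)\,d\nu(b).$$
Thus $\psi(o)=0$ and $-\psi''=\nu$, with Kirchhoff's rule at the vertices. Given $\ka\ge0$, we call $(T,\nu,\ka)$ a \emph{pyramid} if $\supp\nu$ contains every leaf and does not contain $o$, and
\begin{equation}\label{obst}
|\psi(a)|\le\sqrt{|a|+\ka}\quad\text{on }T,\qquad\qquad \psi(a)=\pm\sqrt{|a|+\ka}\quad\text{on }\supp\nu^\pm .
\end{equation}
Its energy is $\EE=\int_T\psi\,d\nu=\int_T(\psi')^2$.

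Let $b_1,\dots,b_N$ be the leaves. A \emph{realization} of the pyramid consists of heights $\ga_n\to+\infty$ and centres $\xi_{1,n},\dots,\xi_{N,n}\in S$ such that
$$\ga_n^{-2}\ka_n\to\ka,\qquad\qquad \ga_n^{-2}L(\xi_{i,n},\xi_{j,n})\to b_i\wedge b_j\quad(i\ne j).$$
Such centres exist for every tree and every $\ga_n\to+\infty$, see Section \ref{approx}. For $a\in T$ put $\xi_n(a)=\xi_{i,n}$, where $i$ is the least index with $a\in[o,b_i]$. The realization defines the functions
\begin{equation}\label{Un}
U_n=\frac1{\ga_n}\int_TM_{\xi_n(a),\,|a|\ga_n^2}\,d\nu(a).
\end{equation}
We can now state the classification.

\begin{theo}\label{teo1}
{\rm(a)} Every Palais--Smale sequence has a subsequence of the form
\begin{equation}\label{dec}
u_n=u_0+U_n^1+\dots+U_n^m+o(1)\qquad\text{in the norm of }\bar H .
\end{equation}
Here $u_0$ solves \eqref{mt}, $m\ge0$, and the $U_n^l$ are realizations of pyramids whose heights satisfy $\ga_n^{l+1}/\ga_n^l\to+\infty$. Its level is
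\begin{equation}\label{level}
c=J_\la(u_0)+2\pi(\EE_1+\dots+\EE_m).
\end{equation}
{\rm(b)} Conversely, take any solution $u_0$ of \eqref{mt} and any realizations $U_n^1,\dots,U_n^m$ of any pyramids, with $\ga_n^{l+1}/\ga_n^l\to+\infty$. Then there is a Palais--Smale sequence satisfying \eqref{dec} and \eqref{level}.
\end{theo}

\noindent Every pyramid has $\EE\ge1$ and at most $2\EE$ leaves. The correction $o(1)$ in (b) has to be chosen, because $J_\la'$ is not uniformly continuous on bounded sets.

\medskip
Here are some examples with $\ka=0$. If $T=[0,1]$ and $\nu=\delta_1$, then $U_n$ is a normalized Moser function and $\EE=1$. If $T$ is a segment and $\nu$ is arbitrary, we recover the radial pyramids of \cite{CT}. Now let $T$ be a fork, with $|b_1|=|b_2|=1$ and $b_1\wedge b_2=\tau\in(0,1)$, and let
\begin{equation}\label{fork}
\nu=\frac{\delta_{b_1}\pm\delta_{b_2}}{1\pm\tau},\qquad\text{so that}\qquad\EE=\frac2{1\pm\tau}.
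\end{equation}
At the branch point $\psi$ equals $2\tau/(1+\tau)\le\sqrt\tau$ or $0$, so \eqref{obst} holds by concavity of the square root. These sequences have two peaks, at distance roughly $e^{-\tau\ga_n^2/2}$. Their levels cover $(2\pi,4\pi)\cup(4\pi,+\infty)$.

Forks show that radial profiles do not give a complete description. With the plus sign we have $\EE<2$, so a sum of mutually orthogonal radial pyramids approximating $U_n$ could have only one term. But $A_{\ga_n^2}U_n\sim\ga_n$ at both peaks, and for a radial pyramid this would force $\tau\ge1$.

\medskip
So compactness fails at every level $c\ge2\pi$. Our next results show that almost all of this failure is invisible to the topology of the sublevels. We identify $\bar H$ with $H^1(S)/\R$, so that diffeomorphisms of $S$ act on it. For a smooth vector field $X$ with flow $\Phi_t$, let $\Sop X$ be the trace-free symmetric part of $\nabla X$, and put
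$$\|X\|_*=\|X\|_\infty+\|\Sop X\|_\infty,\qquad\qquad \delta J_\la(u)[X]=\frac d{dt}\Big|_{t=0}J_\la(u\circ\Phi_t).$$
This norm controls the quasiconformal distortion of the flow, but not the divergence of $X$. We call a Palais--Smale sequence \emph{stationary} if
\begin{equation}\label{stat}
\sup_{\|X\|_*\le1}\big|\delta J_{\la_n}(u_n)[X]\big|\to0 .
\end{equation}
For instance, exact solutions satisfy \eqref{stat}.

\begin{theo}\label{teo2}
Every stationary Palais--Smale sequence at level $c$ has a subsequence of the form
$$u_n=u_0+\sum_{j=1}^k\sigma_j\frac{M_{\xi_{j,n},s_{j,n}}}{\sqrt{s_{j,n}}}+o(1)\qquad\text{in the norm of }\bar H .$$
Here $u_0$ solves \eqref{mt}, $k\ge0$, $\sigma_j=\pm1$, $s_{j,n}\to+\infty$, $\ka_n/s_{j,n}\to0$, and the $k$ terms of the sum are asymptotically orthogonal. In particular $c=J_\la(u_0)+2\pi k$.
\end{theo}

The point of \eqref{stat} is that min-max sequences can always be chosen to satisfy it. For fixed $\la>0$ let
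$$\KK_\la=\big\{J_\la(u_0)+2\pi k\ :\ u_0\text{ solves \eqref{mt}},\ k=0,1,2,\dots\big\}.$$

\begin{theo}\label{teo3}
Let $\la>0$. The set $\KK_\la$ is closed, and the following hold.

\noindent{\rm(a)} If $[a,b]\cap\KK_\la=\emptyset$, then $\{J_\la\le a\}$ is a strong deformation retract of $\{J_\la\le b\}$.

\noindent{\rm(b)} Let $K$ be a compact metric space, $K_0\subset K$ closed, and $\phi_0\in C(K_0,\bar H)$. Assume that
$$c=\inf\Big\{\max_KJ_\la\circ\phi\ :\ \phi\in C(K,\bar H),\ \phi|_{K_0}=\phi_0\Big\}>\max_{K_0}J_\la\circ\phi_0 .$$
Then there is a stationary Palais--Smale sequence at level $c$, and so $c\in\KK_\la$. In particular, if $c$ is not a nonnegative multiple of $2\pi$, then \eqref{mt} has a nontrivial solution.
\end{theo}

\noindent Thus, for min-max purposes, the conclusion of Struwe's theorem is valid in dimension two, although it is false for general Palais--Smale sequences. We do not decide which elements of $\KK_\la$ actually carry topology. That depends on the lower order terms of $f$, which our results do not see.

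\medskip
The flat case follows by reflection. Let $S$ be the conformal double of $\Omega$, with reflection $\iota$ and a smooth $\iota$-invariant conformal metric $g$. The Euclidean area element becomes $h\,dv_g$, with $h$ positive, even and Lipschitz. Let $\hat u\in\bar H$ denote the odd extension of $u\in H^1_0(\Omega)$.

\begin{theo}\label{teo4}
Assume that $f$ is odd.

\noindent{\rm(a)} A sequence $w_n\in H_0^1(\Omega)$ has a subsequence whose distance from a Palais--Smale sequence of $I_{\la_n}$ tends to zero if and only if $\hat w_n$ has a subsequence of the form \eqref{dec}.

\noindent{\rm(b)} Theorem \ref{teo3} holds for $I_\la$ on $H_0^1(\Omega)$. Here $\KK_\la$ is the set of the numbers $I_\la(u_0)+2\pi k$ with $u_0$ a solution of \eqref{flat}, and stationarity refers to the odd extensions.
\end{theo}

\noindent For example, the fork \eqref{fork} with the minus sign gives a single Moser function approaching $\partial\Omega$, at the level $2\pi/(1-\tau)$.

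\medskip
We end with the ideas of the proofs and their origin. Concentration on a logarithmic scale, and the obstacle $\sqrt t$, go back to Moser \cite{Mo}. The radial pyramids are those of \cite{CT}. Centres which merge at an exponential rate already appear, for general bounded sequences, in the orthogonality conditions of \cite{BMM}. Our main step shows that the nonlinear term may be averaged around each point $x$ over a ball of area $\la_n^{-1}e^{-u_n(x)^2}$, at a negligible cost in $H^{-1}$. This writes $u_n-u_0$ as an integral of Moser functions. A lower bound for the mass near each point of contact with the obstacle then leaves only finitely many centres. For the converse we use Moreau's proximal map \cite{Mor} in place of a Lyapunov--Schmidt reduction. Adding a Pohozaev condition to a min-max sequence is an idea used by Jeanjean \cite{Je} for the group of dilations. We apply it to all quasiconformal flows, within the metric critical point theory of \cite{CDM}.

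\medskip
Section \ref{approx} contains the estimates for Moser functions and pyramids. In Section \ref{variat} we state four intermediate results and deduce the theorems from them. The decomposition is proved in Section \ref{sec4}, and the other three results in Appendices \ref{appeA}, \ref{appeB} and \ref{appeC}.

\section{The approximating sequences}\label{approx}
\noindent The Green function of $S$ satisfies $4\pi G=L+O(1)$, and the area of $B(\xi,s)$ is comparable to $e^{-s}$. The triangle inequality gives
\begin{equation}\label{ultra}
L(x,z)\ge\min\{L(x,y),L(y,z)\}-\log4 .
\end{equation}
We use isothermal charts from a fixed finite atlas, translated so that a given point is the origin. They are defined on $\{|y|\le r_0\}$ for a fixed $r_0>0$.

\begin{lem}\label{lgram}
Uniformly for $\xi,\xi'\in S$ and $s,s'\ge0$,
\begin{equation}\label{gram}
\langle M_{\xi,s},M_{\xi',s'}\rangle=4\pi\min\{s,s',L(\xi,\xi')\}+O(1).
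\end{equation}
Moreover, let $\tilde M_{\xi,s}=\min\{s,\log_+(r_0^2/|y|^2)\}$ in a chart $y$ centred at $\xi$, extended by zero. Then $\|\nabla(M_{\xi,s}-\tilde M_{\xi,s})\|_{L^2}=O(1)$.
\end{lem}

\begin{proof}[\bf Proof:]
The function $M_{\xi,s}$ is the mean of $4\pi G(\cdot,z)$ over $z\in B(\xi,s)$. Hence
$$M_{\xi,s}=\min\{s,L(\cdot,\xi)\}+O(1).$$
If $s\le s'$, the right-hand side equals $\min\{s,L(\xi',\xi)\}+O(1)$ on $B(\xi',s')$, by \eqref{ultra}. This proves \eqref{gram}. Next, $\|\nabla\tilde M_{\xi,s}\|_{L^2}^2=4\pi s$. By \eqref{moser} and \eqref{gram}, both $\int_S\nabla\tilde M_{\xi,s}\cdot\nabla M_{\xi,s}$ and $\|M_{\xi,s}\|^2$ equal $4\pi s+O(1)$. Expanding the square gives the last assertion.
\end{proof}

The next lemma says that a function can be far from its means at depth $s$ only on a set much smaller than a single ball $B(\xi,s)$.

\begin{lem}\label{ltru}
There are $c,C,s_0>0$ such that, for $\|\varphi\|\le1$, $s\ge s_0$ and $\rho\ge1$,
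$$\big|\{x\in S:|\varphi(x)-A_s\varphi(x)|>\rho\}\big|\le Ce^{-s-c\rho^2}.$$
\end{lem}

\begin{proof}[\bf Proof:]
Cover $S$ by balls $B_j$ of radius $e^{-s/2}$ whose doubles $2B_j$ have bounded overlap. Put $q_j=\|\nabla\varphi\|_{L^2(2B_j)}$, so that $q_j\le1$ and $\sum_jq_j^2\le C$. By the Poincar\'e inequality, on $B_j$ the function $A_s\varphi$ differs from the mean of $\varphi$ over $2B_j$ by at most $Cq_j$. Trudinger's inequality \cite{Tr} on $2B_j$ then bounds the area of the part of our set lying in $B_j$ by
$$Ce^{-s}e^{-2c\rho^2/q_j^2}\le Ce^{-s}e^{-c\rho^2}e^{-c/q_j^2}\le Cq_j^2\,e^{-s-c\rho^2}.$$
Now sum over $j$.
\end{proof}

The obstacle in \eqref{obst} comes from the following bound.

\begin{lem}\label{ljen}
Assume that $\la_n\FF(v_n)$ is bounded. Then for every $\e\in(0,1)$ there is $C_\e$ such that
$$(1-\e)|A_sv_n(\xi)|^2\le s+\ka_n+C_\e\qquad\text{for all }\xi\in S,\ s\ge0 .$$
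\end{lem}

\begin{proof}[\bf Proof:]
Since $F(s)\ge e^{(1-\e)s^2}-C_\e$, we have $\int_Se^{(1-\e)v_n^2}dv_g\le C_\e e^{\ka_n}$. Apply Jensen's inequality on $B(\xi,s)$.
\end{proof}

We turn to pyramids. For $a\ne o$ let $T_a=\{b\in T:a\in[o,b]\}$. Then $\psi(a)$ is the integral of $\nu(T_{a'})$ over $a'\in[o,a]$ with respect to length. Hence the derivative of $\psi$ at $a$, taken from the side of the root, is $\nu(T_a)$.

At a leaf $b$ the function $|\psi|$ reaches the obstacle from below. Its slope there is therefore at least that of the obstacle, which means
\begin{equation}\label{leaf}
\psi(b)\,\nu(\{b\})\ge\tfrac12 .
\end{equation}
As $\psi\nu$ is a positive measure, there are at most $2\EE$ leaves. The Cauchy--Schwarz inequality on $[o,b]$ gives $\EE\ge\psi(b)^2/|b|\ge1$.

To construct centres for given heights, work in a chart and put $\xi_{i,n}=\sum_vz_{v,i}\,e^{-|v|\ga_n^2/2}$. Here $v$ runs over the vertices in $[o,b_i)$, and $z_{v,i}$ is a small vector labelling the edge by which $[o,b_i]$ leaves $v$. Distinct edges receive distinct labels.

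\begin{lem}\label{lW}
Let $W_n=U_n^1+\dots+U_n^m$ be a sum of realizations of pyramids, with $\ga_n^{l+1}/\ga_n^l\to+\infty$. Then $W_n\rightharpoonup0$ in $\bar H$, $\|W_n\|^2\to4\pi\sum_l\EE_l$, and
\begin{equation}\label{below}
\limsup_{n\to\infty}\ \sup_{\xi\in S,\ s\ge1}\frac{|A_sW_n(\xi)|}{\sqrt{s+\ka_n}}\le1 .
\end{equation}
\end{lem}

\begin{proof}[\bf Proof:]
The functions $M_{\xi,s}$ are bounded in $L^2(S)$, so $U_n^l\to0$ in $L^2(S)$. By \eqref{gram}, $\|U_n^l\|^2\to4\pi\EE_l$, and $|\langle U_n^l,U_n^{l'}\rangle|\le C\ga_n^l/\ga_n^{l'}$ for $l<l'$. This gives the first two assertions.

For \eqref{below}, consider one term $U_n$, with height $\ga=\ga_n$. Put $t=s/\ga^2$ and $\ell_j=\ga^{-2}L(\xi,\xi_{j,n})$, and choose $i$ with $\ell_i$ maximal. By \eqref{ultra}, $\ell_j=\min\{\ell_i,b_i\wedge b_j\}+o(1)$ for $j\neq i$, uniformly in $\xi$. Let $a$ be the point of $[o,b_i]$ with $|a|=\min\{t,\ell_i,|b_i|\}$. Then \eqref{gram} gives
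$$A_sU_n(\xi)=\ga\big(\psi(a)+o(1)\big).$$
Fix $R>1$. For $t\in[1/R,R]$ it follows that $|A_sU_n(\xi)|\le(1+o(1))\sqrt{s+\ka_n}$. For all other $s\ge1$, \eqref{gram} gives
$$|A_sU_n(\xi)|\le C\ga^{-1}\min\{s,\ga^2\}\le C\sqrt{s/R}.$$
For large $n$, each $s$ falls under the first case for at most one $l$. So the left-hand side of \eqref{below} is at most $1+Cm/\sqrt R$, and $R$ is arbitrary.
\end{proof}

\section{Reduction to trees and proof of the main results}\label{variat}
\noindent The first intermediate result is the decomposition. It is proved in Section \ref{sec4}.

\begin{prop}\label{pdec}
Every Palais--Smale sequence has a subsequence which satisfies \eqref{dec} and $\la_n\FF(u_n)\to\la\FF(u_0)$.
\end{prop}

The second one produces a Palais--Smale sequence close to any sequence of the form \eqref{dec}. See Appendix \ref{appeA}.

\begin{prop}\label{pprox}
Let $u_0$ solve \eqref{mt}, let $W_n$ be as in Lemma \ref{lW}, and let $w_n=u_0+W_n+o(1)$ in $\bar H$. Let $v_n$ be the unique minimizer in $\bar H$ of the strictly convex functional
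$$v\mapsto\tfrac12\|v-2w_n\|^2+\la_n\FF(v).$$
Then $\|v_n-w_n\|\to0$, $\|J'_{\la_n}(v_n)\|\to0$ and $\la_n\FF(v_n)\to\la\FF(u_0)$.
\end{prop}

The third one is a Pohozaev identity on the tree. See Appendix \ref{appeB}.

\begin{prop}\label{ppoh}
If the sequence in Proposition \ref{pdec} is stationary, then each of its pyramids satisfies
\begin{equation}\label{poh}
\nu(T_a)^2=\int_{T_a}\frac{d\nu}{\psi}\qquad\text{for every }a\in T\set\{o\}.
\end{equation}
\end{prop}

For the last one, recall from \cite{CDM} the \emph{weak slope} $|dJ|(u)$ of a continuous function $J$ on a metric space $(E,D)$. It is the supremum of the numbers $\sigma\ge0$ for which there are a neighbourhood $V$ of $u$, a number $\delta>0$ and a continuous map $H:V\times[0,\delta]\to E$ with
$$D(H(v,t),v)\le t,\qquad\qquad J(H(v,t))\le J(v)-\sigma t .$$
We use the noncritical interval theorem of \cite{CDM} in the following form.

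\medskip
{\it Let $E$ be complete, and assume that $\inf\{|dJ|(u):a\le J(u)\le b\}>0$. Then there is a continuous map $\eta:E\times[0,1]\to E$ such that $\eta(u,0)=u$, $J(\eta(u,t))\le J(u)$, $\eta(u,t)=u$ whenever $J(u)\le a$, and $J(\eta(u,1))\le a$ whenever $J(u)\le b$.}

\medskip
\noindent The next statement is proved in Appendix \ref{appeC}.

\begin{prop}\label{pmet}
There is a complete metric $D$ on $\bar H$ which induces the norm topology, and for which
\begin{equation}\label{slope}
|dJ_\la|(u)\ge\max\Big\{\|J_\la'(u)\|,\ \sup_{\|X\|_*\le1}|\delta J_\la(u)[X]|\Big\}.
\end{equation}
If $S$ is the double of $\Omega$ and $f$ is odd, the same holds on the subspace of odd functions, with $X$ restricted to $\iota$-invariant fields.
\end{prop}

\begin{proof}[{\bf Proof (of Theorem \ref{teo1}):}]
By Lemma \ref{lW}, a sequence of the form \eqref{dec} satisfies $\|u_n\|^2\to\|u_0\|^2+4\pi\sum_l\EE_l$. So (a) follows from Proposition \ref{pdec}, and (b) from Proposition \ref{pprox}.
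\end{proof}

\begin{proof}[{\bf Proof (of Theorem \ref{teo2}):}]
By Propositions \ref{pdec} and \ref{ppoh}, we only have to determine the pyramids which satisfy \eqref{poh}. By a vertex we mean the root, a leaf or a branch point.

\begin{claim}\label{cedge}
On the closed edge ending at a leaf $b$ we have
\begin{equation}\label{line}
\psi(a)=\frac{|a|+\ka}{\psi(b)} .
\end{equation}
\end{claim}

\begin{proof}[\bf Proof:]
We have $\nu(\{b\})\ne0$ by \eqref{leaf}, so \eqref{poh} at $b$ gives $\nu(\{b\})=1/\psi(b)$. Thus the slope of $|\psi|$ at $b$ is twice that of the obstacle, and $b$ is an isolated point of contact. Let $(a_0,b)$ be the largest open subinterval of the edge without points of contact. The measure $\nu$ vanishes on it, so $\psi$ is affine there with slope $1/\psi(b)$. Since $\psi(b)^2=|b|+\ka$, this is \eqref{line} on $[a_0,b]$. The function \eqref{line} does not touch the obstacle for $0<|a|<|b|$. Hence $a_0$ is the first point of the edge.
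\end{proof}

Suppose that $T$ has a branch point other than $o$, and let $v$ be one with $|v|$ maximal. Then $p\ge2$ edges leave $v$, and they end at leaves, say $b_1,\dots,b_p$. Evaluating \eqref{line} at $v$ shows that all the numbers $\psi(b_j)$ are equal to one number $\beta$. It also shows that $v$ is not a point of contact. So on $T_v$ the measure $\nu$ consists of $p$ atoms of mass $1/\beta$. Now \eqref{poh} at $v$ reads $p^2/\beta^2=p/\beta^2$, a contradiction.

Therefore every edge joins $o$ to a leaf. Since $\psi(o)=0$, \eqref{line} gives $\ka=0$. Hence $\nu=\sum_j\pm|b_j|^{-1/2}\delta_{b_j}$, with $b_i\wedge b_j=0$ for $i\ne j$, and $\EE$ is the number of leaves. Setting $s_{j,n}=|b_j|\ga_n^2$ in \eqref{Un}, and collecting the different heights, we obtain the stated form. The orthogonality follows from \eqref{gram}.
\end{proof}

\begin{proof}[{\bf Proof (of Theorem \ref{teo3}):}]
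Let $J_\la(u_n)+2\pi k_n\to c$, where the $u_n$ solve \eqref{mt}. By \eqref{hyp},
$$J_\la(u_n)=\la\int_Sh\Big(\frac12u_nf(u_n)-F(u_n)\Big)dv_g\ge-C .$$
So we may assume that $k_n$ is constant. Solutions belong to $W^{2,2}(S)$, so that $t\mapsto u_n\circ\Phi_t$ is differentiable in $\bar H$ and $\delta J_\la(u_n)=0$. Theorem \ref{teo2} then gives $c\in\KK_\la$. Thus $\KK_\la$ is closed.

By \eqref{slope}, a sequence with $J_\la(u_n)\to c$ and $|dJ_\la|(u_n)\to0$ is a stationary Palais--Smale sequence. If $[a,b]\cap\KK_\la=\emptyset$, Theorem \ref{teo2} therefore shows that $|dJ_\la|$ is bounded away from zero on $J_\la^{-1}([a,b])$. The noncritical interval theorem gives (a).

In the situation of (b), suppose that there is no stationary Palais--Smale sequence at level $c$. Then $|dJ_\la|$ is bounded away from zero on $J_\la^{-1}([c-\e,c+\e])$ for some $\e>0$. We may assume that $c-\e>\max_{K_0}J_\la\circ\phi_0$. Take an admissible $\phi$ with $\max J_\la\circ\phi\le c+\e$, and let $\eta$ be the deformation for this interval. Then $\eta(\phi(\cdot),1)$ is admissible, and $J_\la\le c-\e$ on its image. This contradicts the definition of $c$.
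\end{proof}

\begin{proof}[{\bf Proof (of Theorem \ref{teo4}):}]
The functional $J_\la$ is invariant under $u\mapsto-u\circ\iota$, and $J_\la(\hat u)=2I_\la(u)$. So the gradient of $J_\la$ at an odd function is odd. Consequently $u_n$ is a Palais--Smale sequence for $I_{\la_n}$ if and only if $\hat u_n$ is one for $J_{\la_n}$. Part (a) follows from Propositions \ref{pdec} and \ref{pprox}, because the minimizer associated to an odd function is odd, by uniqueness.

For odd $u$ we have $\delta J_\la(u)[X]=\delta J_\la(u)[\iota_*X]$. So it suffices to test \eqref{stat} on invariant fields. The proof of Theorem \ref{teo3} now applies in the odd subspace, provided that $k$ is even in Theorem \ref{teo2} for odd sequences.

Let $e_j=M_{\xi_{j,n},s_{j,n}}/\sqrt{s_{j,n}}$, and pass to a subsequence along which all scalar products below converge. Since $u_n-u_0$ is odd,
$$\sum_j\sigma_j\langle e_j,e_i\circ\iota\rangle\to-4\pi\sigma_i\qquad\text{for each }i .$$
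By \eqref{gram} the limits of the products $\langle e_j,e_i\circ\iota\rangle$ are nonnegative. At most one of them is nonzero, for otherwise \eqref{gram} and \eqref{ultra} would contradict the orthogonality of the $e_j$. For that index $j$ we get $\sigma_j=-\sigma_i$ and $\|e_j-e_i\circ\iota\|\to0$. So $i\mapsto j$ is an involution without fixed points, and $k$ is even.
\end{proof}

\section{Proof of Proposition \ref{pdec}}\label{sec4}
\noindent Let $u_n$ satisfy \eqref{PS}. We pass to subsequences without further mention. Since $F(s)=o(sf(s))$ at infinity,
$$J_{\la_n}(u_n)-\tfrac14\langle J'_{\la_n}(u_n),u_n\rangle\ge\tfrac14\|u_n\|^2-C .$$
Hence $u_n$ is bounded, and so is
$$\la_n\int_Shu_nf(u_n)\,dv_g=\|u_n\|^2+o(1).$$
Let $u_n\to u_0$ weakly, in $L^2(S)$ and almost everywhere. The last bound makes $\la_nf(u_n)$ and $\la_nF(u_n)$ equi-integrable. So they converge in $L^1(S)$ to $\la f(u_0)$ and $\la F(u_0)$. It follows that $\la_n\FF(u_n)\to\la\FF(u_0)$ and that $u_0$ solves \eqref{mt}. By Trudinger's inequality $f(u_0)\in L^p(S)$ for all finite $p$, so $u_0\in C^1(S)$.

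We fix Borel representatives of the $u_n$ and put
$$s_n(x)=u_n(x)^2-\ka_n .$$

\begin{claim}\label{clow}
There are $R_n\to+\infty$ and $c_0>0$ such that the sets $Y_n=\{|u_n|\ge R_n\}$ satisfy
$$c_0u_n^2\le s_n\le u_n^2\ \text{ on }Y_n,\qquad\qquad \la_nf(u_n)1_{S\setminus Y_n}\to\la f(u_0)\ \text{ in }L^2(S).$$
\end{claim}

\begin{proof}[\bf Proof:]
Let $\la>0$, so that $\ka_n=0$. By dominated convergence, the limit holds with any fixed $R>\|u_0\|_\infty$ in place of $R_n$. So it holds if $R_n\to+\infty$ slowly enough.

Let $\la=0$. Choose $c\in(0,1)$ such that $\int_Se^{2cu_n^2}dv_g$ is bounded, and put $R_n^2=(1+c/4)\ka_n$. The inequalities on $Y_n$ are clear. Outside $Y_n$,
$$\la_n^2f(u_n)^2\le Ce^{-2\ka_n+(2+c)u_n^2}\le Ce^{-2\ka_n+(2-c)R_n^2}\,e^{2cu_n^2}\le Ce^{-c\ka_n/2}\,e^{2cu_n^2},$$
and the integral of the right-hand side tends to zero.
\end{proof}

Consider the positive measures
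$$d\mu_n=\frac{\la_n}{4\pi}\,hu_nf(u_n)1_{Y_n}\,dv_g ,$$
whose masses are bounded. By \eqref{PS} and Claim \ref{clow}, uniformly for $\|\varphi\|\le1$,
\begin{equation}\label{weak}
\langle u_n-u_0,\varphi\rangle=4\pi\int_{Y_n}\frac{\varphi}{u_n}\,d\mu_n+o(1).
\end{equation}

\begin{claim}\label{csmooth}
There are Borel sets $E_n\subset Y_n$ with $\mu_n(Y_n\setminus E_n)\to0$ such that
\begin{equation}\label{contact}
A_{s_n(x)}u_n(x)=(1+o(1))\,u_n(x)\qquad\text{uniformly for }x\in E_n,
\end{equation}
and
\begin{equation}\label{repr}
u_n=u_0+\int_{E_n}\frac{M_{x,s_n(x)}}{u_n(x)}\,d\mu_n(x)+o(1)\qquad\text{in }\bar H .
\end{equation}
\end{claim}

\begin{proof}[\bf Proof:]
We first show that
\begin{equation}\label{key}
\sup_{\|\varphi\|\le1}\int_{Y_n}\frac{|\varphi(x)-A_{s_n(x)}\varphi(x)|}{|u_n(x)|}\,d\mu_n(x)\to0 .
\end{equation}
By \eqref{gram}, replacing $s_n(x)$ by its integer part changes the numerator by $O(1)$, and hence the integral by $O(1/R_n)$.

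Fix $\delta>0$. For an integer $s$ let $Y_{n,s}=\{x\in Y_n:s\le s_n(x)<s+1\}$ and $g_s=|\varphi-A_s\varphi|$. The points of the sets $Y_{n,s}$ at which $g_s\le\delta\sqrt s$ contribute at most $\delta\mu_n(S)$ altogether. For large $s$, Lemma \ref{ltru} gives
$$\int_{\{g_s>\delta\sqrt s\}}g_s\,dv_g\le C_\delta\,e^{-s-c\delta^2s/2}.$$
On $Y_{n,s}$ we have $u_n^2\le(s+1)/c_0$. Since $\log|f(u)|\sim u^2$, it follows that
$$\la_nh|f(u_n)|\le C_\delta\,e^{s+c\delta^2s/4}\qquad\text{on }Y_{n,s}.$$
So the remaining points contribute at most $C_\delta\sum e^{-c\delta^2s/4}$, where the sum is over $s\ge c_0R_n^2-1$. This tends to zero, and \eqref{key} follows because $\delta$ is arbitrary.

Apply \eqref{key} to a fixed multiple of $u_n$. Chebyshev's inequality gives the sets $E_n$ and \eqref{contact}. By \eqref{weak}, \eqref{key} and \eqref{moser}, formula \eqref{repr} holds with $Y_n$ in place of $E_n$. The integrand is bounded in $\bar H$, so $Y_n\setminus E_n$ contributes $o(1)$.
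\end{proof}

If $E_n$ is empty along a subsequence, then \eqref{dec} holds with $m=0$. From now on we assume that $E_n\neq\emptyset$.

\begin{claim}\label{ccentres}
There are an integer $N$, points $\xi_{1,n},\dots,\xi_{N,n}$ and Borel maps $i_n:E_n\to\{1,\dots,N\}$ such that
\begin{equation}\label{near}
L(x,\xi_{i_n(x),n})\ge(1-o(1))\,s_n(x)\qquad\text{uniformly for }x\in E_n .
\end{equation}
\end{claim}

\begin{proof}[\bf Proof:]
Fix $\theta\in[1/2,1)$. Let $x\in E_n$ and $s=s_n(x)$, and recall that $\ka_n\le Cs$. All error terms below are uniform in $x$. By \eqref{contact} and Lemma \ref{ljen},
$$|A_su_n(x)-A_{\theta s}u_n(x)|\ge\sqrt{s+\ka_n}-\sqrt{\theta s+\ka_n}-o(\sqrt s)\ge\frac{(1-\theta)s}{2\sqrt{s+\ka_n}}-o(\sqrt s).$$
On the other hand, take the scalar product of \eqref{repr} with $M_{x,s}-M_{x,\theta s}$. By \eqref{gram},
$$A_su_n(x)-A_{\theta s}u_n(x)=\int_{E_n}\frac{\min\{s,s_n(z),L(x,z)\}-\min\{\theta s,s_n(z),L(x,z)\}}{u_n(z)}\,d\mu_n(z)+o(\sqrt s).$$
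The integrand vanishes unless $z\in B(x,\theta s)$ and $s_n(z)>\theta s$. In that case its modulus is at most $(1-\theta)s/\sqrt{\theta s+\ka_n}$. Comparing the two formulas, we find
$$\mu_n(B(x,\theta s))\ge\frac{\sqrt\theta}2-o(1).$$
Hence there is a sequence $\theta_n\to1$ such that, for large $n$, all the balls $B_x=B(x,\theta_ns_n(x))$ with $x\in E_n$ satisfy
$$\mu_n(B_x)\ge\tfrac13 .$$
In particular, $s_n$ is bounded on $E_n$ for each such $n$, since $\mu_n$ has no atoms.

We now select balls, starting from the smallest. Choose $\xi_{1,n}\in E_n$ at which $s_n$ is within $1$ of its supremum over $E_n$. Discard all $x$ for which $B_x$ meets $B_{\xi_{1,n}}$, and repeat with the remaining points. The selected balls are disjoint, so the process stops after at most $3\mu_n(S)$ steps. We may assume that the number $N$ of steps does not depend on $n$.

If $x$ is discarded at step $i$, put $i_n(x)=i$. Then $s_n(x)\le s_n(\xi_{i,n})+1$, and so $d(x,\xi_{i,n})\le3e^{-\theta_ns_n(x)/2}$. This is \eqref{near}.
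\end{proof}

By \eqref{near} and \eqref{gram},
\begin{equation}\label{move}
\big\|M_{x,s_n(x)}-M_{\xi_{i_n(x),n},\,s_n(x)}\big\|=o\big(\sqrt{s_n(x)}\big)\qquad\text{uniformly for }x\in E_n .
\end{equation}
So in \eqref{repr} we may move the centre of each Moser function from $x$ to $\xi_{i_n(x),n}$.

\begin{claim}\label{cscales}
There are heights $\ga_n^1,\dots,\ga_n^m\to+\infty$ with $\ga_n^{l+1}/\ga_n^l\to+\infty$, and a constant $\Lambda$, such that $E_n$ is the disjoint union of the nonempty sets
$$E_n^l=\{x\in E_n:\Lambda^{-1}\le s_n(x)/(\ga_n^l)^2\le\Lambda\}.$$
\end{claim}

\begin{proof}[\bf Proof:]
Suppose that, along a subsequence, there are points $x_n^1,\dots,x_n^m\in E_n$ with $s_n(x_n^{l+1})/s_n(x_n^l)\to+\infty$. Put $\ga_n^l=s_n(x_n^l)^{1/2}$ and $e_n^l=M_{x_n^l,s_n(x_n^l)}/\ga_n^l$. By \eqref{gram} the $e_n^l$ are asymptotically orthogonal, and $\|e_n^l\|^2\to4\pi$. By \eqref{contact}, $|\langle u_n,e_n^l\rangle|\ge4\pi-o(1)$. Bessel's inequality gives $4\pi m\le\sup_n\|u_n\|^2$.

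Choose the subsequence and the points so that $m$ is maximal. If no constant $\Lambda$ had the required property, we could add one more point along a further subsequence.
\end{proof}

We can now construct the pyramids. Fix $l$ and write $\ga=\ga_n^l$. Since $\ka_n\le C\ga^2$, we may assume that the limits
$$\ka=\lim\ga^{-2}\ka_n\in[0,+\infty),\qquad\qquad \tau_{ij}=\lim\ga^{-2}L(\xi_{i,n},\xi_{j,n})\in[0,+\infty]$$
exist, with $\tau_{ii}=+\infty$. By \eqref{ultra}, $\tau_{ik}\ge\min\{\tau_{ij},\tau_{jk}\}$. So we obtain a tree $\tilde T$ from $\{1,\dots,N\}\times[0,\Lambda]$ by identifying $(i,t)$ with $(j,t)$ whenever $t\le\tau_{ij}$. In this tree $(i,t)\wedge(j,t')=\min\{t,t',\tau_{ij}\}$.

For $a=(i,t)$ put $M_{n,a}=\ga^{-1}M_{\xi_{i,n},t\ga^2}$. By \eqref{gram},
\begin{equation}\label{limgram}
\langle M_{n,a},M_{n,b}\rangle\to4\pi\,(a\wedge b)\qquad\text{uniformly in }a,b .
\end{equation}
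In particular, the choice of the pair $(i,t)$ representing a point of $\tilde T$ changes $M_{n,a}$ only by $o(1)$.

Define $p_n:E_n^l\to\tilde T$ by $p_n(x)=(i_n(x),s_n(x)/\ga^2)$. Let $\nu_n^\pm$ be the image under $p_n$ of the measure $\ga|u_n|^{-1}\mu_n$, restricted to $E_n^l\cap\{\pm u_n>0\}$. These measures have bounded mass and are supported in $\{|a|\ge\Lambda^{-1}\}$. Let $\nu^\pm$ be their weak limits, and put $\nu_n=\nu_n^+-\nu_n^-$ and $\nu=\nu^+-\nu^-$.

By \eqref{move}, the contribution of $E_n^l$ to \eqref{repr} is $\int M_{n,a}\,d\nu_n(a)+o(1)$. Since $a\wedge b$ is continuous, \eqref{limgram} gives
$$\Big\|\int_{\tilde T}M_{n,a}\,d(\nu_n-\nu)(a)\Big\|^2=4\pi\iint(a\wedge b)\,d(\nu_n-\nu)(a)\,d(\nu_n-\nu)(b)+o(1)\to0 .$$
Thus \eqref{dec} holds with $U_n^l=\int M_{n,a}\,d\nu(a)$.

It remains to check that this is the realization of a pyramid. Let $\psi$ be the potential of $\nu$. Take the scalar product of \eqref{dec} with $M_{n,(i,t)}$. The function $u_0$ and the terms with other heights contribute $o(1)$, so
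\begin{equation}\label{means}
\ga^{-1}A_{t\ga^2}u_n(\xi_{i,n})\to\psi(i,t)\qquad\text{uniformly on }\tilde T .
\end{equation}
Lemma \ref{ljen} now gives $|\psi(a)|\le\sqrt{|a|+\ka}$. By \eqref{means}, \eqref{move} and \eqref{contact}, uniformly for $x\in E_n^l$,
$$\psi(p_n(x))=\frac{u_n(x)}\ga+o(1)=\operatorname{sign}(u_n(x))\sqrt{|p_n(x)|+\ka}+o(1).$$
Hence $\psi(a)=\pm\sqrt{|a|+\ka}$ on $\supp\nu^\pm$. In particular $\nu^+$ and $\nu^-$ have disjoint supports, so they are the positive and negative parts of $\nu$. The same formula shows that $\psi\not\equiv0$, because $E_n^l\ne\emptyset$. So $\nu\neq0$.

Let $T$ be the union of the segments joining $o$ to the points of $\supp\nu$. Then $(T,\nu,\ka)$ is a pyramid. For each leaf choose a representative $(i,t)$, and take $\xi_{i,n}$ as its centre. Two distinct leaves $(i,t)$ and $(j,t')$ satisfy $(i,t)\wedge(j,t')=\tau_{ij}$, since neither lies on the segment from $o$ to the other. So these centres form a realization, and $U_n^l$ agrees with \eqref{Un} up to $o(1)$. Proposition \ref{pdec} is proved. \qed

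\begin{appendices}
\section{The nonlinear correction}\label{appeA}

\begin{proof}[{\bf Proof (of Proposition \ref{pprox}):}]
The minimizer exists and is unique, because $\FF$ is convex, continuous and nonnegative. Comparison with $v=0$ shows that $\|v_n\|$ and $\la_n\FF(v_n)$ are bounded. The Euler--Lagrange equation is $\la_n\FF'(v_n)=2w_n-v_n$, that is,
$$J_{\la_n}'(v_n)=2z_n,\qquad\text{where }z_n=v_n-w_n .$$
Moreover, $z_n$ minimizes
$$Q_n(z)=\tfrac12\|z\|^2-\langle z,w_n\rangle+\la_n\FF(w_n+z).$$
We estimate $Q_n(z_n)$ from both sides.

\begin{claim}\label{cupper}
We have $\limsup Q_n(z_n)\le\la\FF(u_0)$.
\end{claim}

\begin{proof}[\bf Proof:]
Fix $0<\theta<\theta'<1$. By \eqref{below}, for large $n$ and $s\ge1$,
$$\big\{\theta|W_n|>\theta'\sqrt{s+\ka_n}\big\}\subset\big\{|W_n-A_sW_n|>\tfrac12(\theta'-\theta)\sqrt s\big\}.$$
By Lemma \ref{ltru} the area of this set is at most $Ce^{-s}$ when $s$ is larger than a constant. Choose $p>1$ with $p\theta'^2<1$. Integrating the distribution function, we obtain
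$$\int_Se^{p\theta^2W_n^2}dv_g\le Ce^{p\theta'^2\ka_n}.$$
If $\la>0$, then $\ka_n=0$, and $F(u_0+\theta W_n)$ is equi-integrable because $u_0$ is bounded. If $\la=0$, then $u_0=0$ and $\la_n\FF(\theta W_n)\le Ce^{-(1-p\theta'^2)\ka_n}\to0$. In both cases
$$\la_n\FF(u_0+\theta W_n)\to\la\FF(u_0).$$
Test $Q_n$ with $z=u_0+\theta W_n-w_n=-(1-\theta)W_n+o(1)$. This gives $\limsup Q_n(z_n)\le\la\FF(u_0)+C(1-\theta)$, where $C$ does not depend on $\theta$. Now let $\theta\to1$.
\end{proof}

\begin{claim}\label{clower}
We have $Q_n(z_n)\ge\frac12\|z_n\|^2+\la\FF(u_0)-o(1)$.
\end{claim}

\begin{proof}[\bf Proof:]
Consider one of the realizations $U_n$ in $W_n$. By \eqref{moser}, Lemma \ref{ljen} and the second condition in \eqref{obst},
$$\langle v_n,U_n\rangle=\frac{4\pi}{\ga_n}\int_TA_{|a|\ga_n^2}v_n(\xi_n(a))\,d\nu(a)\le4\pi\int_T\sqrt{|a|+\ka}\,d|\nu|(a)+o(1)=4\pi\EE+o(1).$$
Summing over the pyramids and using Lemma \ref{lW}, we get
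$$\langle z_n,W_n\rangle=\langle v_n,W_n\rangle-\|W_n\|^2+o(1)\le o(1).$$
Since $\FF$ is convex and $\la\FF'(u_0)=u_0$, we also have
$$\la_n\FF(v_n)\ge\la\FF(u_0)+\langle u_0,v_n-u_0\rangle-o(1)=\la\FF(u_0)+\langle u_0,z_n\rangle-o(1).$$
Insert these two inequalities into $Q_n(z_n)$, using $w_n=u_0+W_n+o(1)$.
\end{proof}

The two claims show that $z_n\to0$ and $Q_n(z_n)\to\la\FF(u_0)$. Hence $J'_{\la_n}(v_n)\to0$ and $\la_n\FF(v_n)\to\la\FF(u_0)$.
\end{proof}

\section{The Pohozaev identity}\label{appeB}
\noindent Changing variables in \eqref{energy}, and subtracting the mean of $u\circ\Phi_t$, one finds for every $u\in\bar H$
\begin{equation}\label{inner}
\begin{split}
\delta J_\la(u)[X]=&\int_S\Sop X(\nabla u,\nabla u)\,dv_g+\la\int_SF(u)\dive(hX)\,dv_g\\
&+\frac{\la}{|S|}\int_SX\cdot\nabla u\,dv_g\int_Shf(u)\,dv_g .
\end{split}
\end{equation}
The first integral is conformally invariant. For fixed $X$, the right-hand side is continuous in $u\in\bar H$.

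\begin{proof}[{\bf Proof (of Proposition \ref{ppoh}):}]
We keep the subsequence and the notation of Section \ref{sec4}. Fix $l$, write $\ga=\ga_n^l$, and fix $i\in\{1,\dots,N\}$. Let $[t_1,t_2]\subset(0,\Lambda)$ be an interval which contains none of the numbers $\tau_{ij}$. Let $\eta$ be a smooth function with $\eta=0$ on $(-\infty,t_1]$ and $\eta=1$ on $[t_2,+\infty)$. In an isothermal chart $y$ centred at $\xi_{i,n}$ define
$$t_n(y)=\ga^{-2}\log\frac1{|y|^2},\qquad\qquad X_n(y)=\ga^2\eta(t_n(y))\,y .$$
The field $X_n$ is smooth and is supported in the shrinking disc $\{t_n\ge t_1\}$. Also $\|X_n\|_\infty\to0$. With $\hat y=y/|y|$, its Euclidean derivative is
$$DX_n=\ga^2\eta(t_n)\,\mathrm{Id}-2\eta'(t_n)\,\hat y\otimes\hat y .$$
Hence $\|X_n\|_*$ is bounded, and $\dive(hX_n)=2\ga^2\eta(t_n)h+O(1)$.

Recall that $\la_nf(u_n)$ and $\la_nF(u_n)$ converge in $L^1(S)$. So, in polar coordinates $(r,\vartheta)$, conditions \eqref{stat} and \eqref{inner} give
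\begin{equation}\label{balance}
\int\eta'(t_n)\big((\partial_ru_n)^2-r^{-2}(\partial_\vartheta u_n)^2\big)\,dy=2\la_n\ga^2\int_S\eta(t_n)hF(u_n)\,dv_g+o(1).
\end{equation}
We write $T_t$ for the set of the points $b\in\tilde T$ with $(i,t)\in[o,b]$.

\begin{claim}
The left-hand side of \eqref{balance} tends to $4\pi\int\eta'(t)\,\nu(T_t)^2\,dt$.
\end{claim}

\begin{proof}[\bf Proof:]
The integral is over the annulus $Z_n=\{t_1\le t_n\le t_2\}$. By Lemma \ref{lgram}, in computing the gradient of a Moser function we may replace $M$ by $\tilde M$, with an error $O(1)$ in $L^2$.

If $\tau_{ij}<t_1$, the distance from $\xi_{j,n}$ to $\xi_{i,n}$ is much larger than the outer radius of $Z_n$. So $\nabla M_{\xi_{j,n},s}=O(1)$ in $L^2(Z_n)$. If $\tau_{ij}>t_2$, this distance is much smaller than the inner radius, and
$$\nabla M_{\xi_{j,n},s}=-\frac{2y}{|y|^2}\,1_{\{t_n(y)<s/\ga^2\}}+O(1)\qquad\text{in }L^2(Z_n).$$
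Both estimates are uniform in $s$.

We insert them into \eqref{dec}. For a height $\ga'\ll\ga$ the indicator vanishes on $Z_n$, and the corresponding term is $O(1/\ga')$ in $L^2(Z_n)$. For a height $\ga'\gg\ga$ the term is $O(\ga/\ga')$. The gradient of $u_0$ tends to zero in $L^2(Z_n)$. Therefore
$$\nabla u_n=-\frac{2y}{\ga|y|^2}\,\nu(T_{t_n(y)})+o(1)\qquad\text{in }L^2(Z_n).$$
The claim follows by changing variables from $r$ to $t_n$.
\end{proof}

\begin{claim}
The right-hand side of \eqref{balance} tends to $4\pi\int\eta'(t)\big(\int_{T_t}\psi^{-1}d\nu\big)\,dt$.
\end{claim}

\begin{proof}[\bf Proof:]
The support of $\eta(t_n)$ has area $O(e^{-t_1\ga^2})$. Where $s_n\le t_1\ga^2/2$ we have $\la_nF(u_n)\le Ce^{2t_1\ga^2/3}$, so these points contribute $o(1)$. For large $n$ they include all points of $E_n^{l'}$ with $l'<l$.

At the other points $\ga^2/u_n^2$ is bounded, and \eqref{hyp} gives
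$$2\ga^2F(u_n)=(1+o(1))\,\frac{\ga^2}{u_n^2}\,u_nf(u_n).$$
By Claims \ref{clow} and \ref{csmooth}, the functions $\la_nu_nf(u_n)1_{S\setminus E_n}$ converge in $L^1(S)$. So $S\setminus E_n$ contributes $o(1)$. On $E_n^{l'}$ with $l'>l$, the factor $\ga^2/u_n^2$ tends to zero uniformly. Hence the right-hand side of \eqref{balance} equals
\begin{equation}\label{rhs}
4\pi\int_{E_n^l}\eta(\ell_n)\,\frac{\ga^2}{u_n^2}\,d\mu_n+o(1),\qquad\text{where }\ell_n(x)=\ga^{-2}L(x,\xi_{i,n}).
\end{equation}

Let $x\in E_n^l$ and $p_n(x)=(j,t)$. By \eqref{near} and \eqref{ultra},
$$\min\{\ell_n(x),t\}=\min\{\tau_{ij},t\}+o(1)\qquad\text{uniformly in }x .$$
Fix $\e>0$, and consider the part of $E_n^l$ where $\ell_n(x)>t+\e$. There the density of $\mu_n$ is at most
$$e^{t\ga^2+o(\ga^2)}\le e^{-\e\ga^2/2}\min\big\{d(x,\xi_{i,n})^{-2},\,e^{(\Lambda+\e)\ga^2}\big\}.$$
So this part has $\mu_n$-measure $O(\ga^2e^{-\e\ga^2/2})=o(1)$. We may therefore replace $\ell_n(x)$ by $\min\{\tau_{ij},t\}$ in \eqref{rhs}.

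By the definition of $\nu^\pm$, the limit of \eqref{rhs} is
$$4\pi\int_{\tilde T}\frac{\eta(\min\{\tau_{ij},t\})}{\sqrt{t+\ka}}\,d|\nu|(j,t).$$
Finally, $(t+\ka)^{-1/2}d|\nu|=\psi^{-1}d\nu$, and $\eta(\min\{\tau_{ij},t\})=\int\eta'(t')1_{T_{t'}}(j,t)\,dt'$. Fubini's theorem gives the claim.
\end{proof}

Since $[t_1,t_2]$ and $\eta$ are arbitrary, $\nu(T_t)^2=\int_{T_t}\psi^{-1}d\nu$ for almost every $t\in(0,\Lambda)$. Both sides are left-continuous in $t$, so the identity holds for every $t\in(0,\Lambda]$. As $i$ is arbitrary, this is \eqref{poh}.
\end{proof}

\section{Proof of Proposition \ref{pmet}}\label{appeC}

\begin{proof}[\bf Proof:]
We allow two kinds of moves in $\bar H=H^1(S)/\R$:
\begin{itemize}
\item $u\mapsto u+\varphi$, at cost $\|\varphi\|$;
\item $u\mapsto u\circ\Phi_1$, at cost $\|X\|_*$, where $\Phi_t$ is the flow of a smooth field $X$.
\end{itemize}
Let $D(u,v)$ be the infimum of the total costs of the finite chains of moves from $u$ to $v$. Moves are reversible at the same cost, so $D$ is a pseudometric. Clearly $D(u,v)\le\|u-v\|$.

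Along a flow, the logarithm of the ratio of the singular values of $d\Phi_t$ grows at a rate at most $2\|\Sop X\|_\infty$. So $\Phi_1$ is $e^{2\|X\|_*}$-quasiconformal. We use two standard facts on quasiconformal maps, see \cite{LV}.
\begin{itemize}
\item[(Q1)] A $K$-quasiconformal homeomorphism $\Phi$ of $S$ acts on $\bar H$, and $K^{-1}\|u\|^2\le\|u\circ\Phi\|^2\le K\|u\|^2$.
\item[(Q2)] There is $\delta_0>0$ such that the $K$-quasiconformal homeomorphisms of $S$ which move no point by more than $\delta_0$ form a compact set for uniform convergence.
\end{itemize}
Moving all additions to the beginning of a chain, we see from (Q1) that $D(u,v)<\e$ implies
\begin{equation}\label{normal}
v=(u+\varphi)\circ\Phi,\qquad\|\varphi\|\le\e e^\e,\qquad\sup_xd(\Phi(x),x)\le\e,
\end{equation}
for some $e^{2\e}$-quasiconformal diffeomorphism $\Phi$.

\begin{claim}
If $D(v_n,u)\to0$, then $\|v_n-u\|\to0$. Hence $D$ is a metric and induces the norm topology.
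\end{claim}

\begin{proof}[\bf Proof:]
By \eqref{normal} it suffices to show that $u\circ\Phi_n\to u$ in norm when $\Phi_n\to\mathrm{id}$ uniformly, with dilatations tending to $1$. By (Q1) and density we may assume that $u$ is smooth. Then $u\circ\Phi_n\to u$ uniformly, hence weakly in $\bar H$. Also $\|u\circ\Phi_n\|\to\|u\|$ by (Q1). So the convergence is strong.
\end{proof}

\begin{claim}
The metric $D$ is complete.
\end{claim}

\begin{proof}[\bf Proof:]
It suffices to find a convergent subsequence when $D(u_n,u_{n+1})<2^{-n}\delta_0$ for all $n\ge1$. Write $u_{n+1}=(u_n+\varphi_n)\circ\Phi_n$ as in \eqref{normal}. Put $\Psi_n=\Phi_1\circ\dots\circ\Phi_{n-1}$. These maps have bounded dilatation and move no point by more than $\delta_0$. Since
$$u_{n+1}\circ\Psi_{n+1}^{-1}=u_n\circ\Psi_n^{-1}+\varphi_n\circ\Psi_n^{-1},$$
the functions $u_n\circ\Psi_n^{-1}$ converge in norm to some $v$, by (Q1). Therefore $u_n=v\circ\Psi_n+o(1)$.

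By (Q2), a subsequence of $\Psi_n$ converges uniformly to a quasiconformal homeomorphism $\Psi$. For $m>n$ the map $\Psi_n^{-1}\circ\Psi_m$ is $K_n$-quasiconformal, with $K_n\to1$. By (Q2) again, the same is true of $\Psi_n^{-1}\circ\Psi$. Let $w$ be smooth. Along the subsequence, $w\circ\Psi_n\to w\circ\Psi$ uniformly, hence weakly, and (Q1) gives
$$\|w\circ\Psi_n\|^2\le K_n\|w\circ\Psi\|^2 .$$
So this convergence is strong. By (Q1) and density, it also holds for $w=v$. Thus a subsequence of $u_n$ converges in norm, and hence for $D$.
\end{proof}

It remains to prove \eqref{slope}. Let $\|\varphi\|\le1$ and $\langle J_\la'(u),\varphi\rangle<-\sigma$. Then $H(v,t)=v+t\varphi$ is admissible in the definition of the weak slope, because $J_\la'$ is continuous.

Let $\|X\|_*\le1$ and $\delta J_\la(u)[X]<-\sigma$, and put $H(v,t)=v\circ\Phi_t$. This map is continuous, and $D(H(v,t),v)\le t$. By \eqref{inner},
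$$\frac d{dt}J_\la(H(v,t))=\delta J_\la(H(v,t))[X]<-\sigma$$
for $v$ near $u$ and $t$ small. So this map is admissible too, and \eqref{slope} follows.

On the odd subspace we allow only odd functions $\varphi$ and $\iota$-invariant fields $X$. These moves preserve the subspace, which is closed and contains $J_\la'(u)$ whenever it contains $u$. The proof is then unchanged.
\end{proof}
\end{appendices}

\end{document}
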